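\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sS}{\mathscr{S}}
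\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\rgamma}{\mathbf{R}\Gamma}

\begin{document}

\title[Heegner points, modular symbols and derived regulators]{On Heegner points, modular symbols and derived $p$-adic regulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\QQ$, $K$ an imaginary quadratic field and $p$ a good ordinary prime. Heegner (or Gross) points and modular symbols each define an element of the determinant of the Selmer complex of $E/K$. Under mild hypotheses we prove that these elements are equal, whatever the rank. This is an exact Gross-Zagier formula in arbitrary rank, and it has two consequences. The anticyclotomic leading term conjecture of Bertolini-Darmon is equivalent to the cyclotomic conjecture of Mazur-Tate-Teitelbaum for $E/K$. When $E$ and its twist by $K$ both have analytic rank one, the Bertolini-Darmon formula holds exactly, with the analytic order of the Tate-Shafarevich group.
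\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $E/\QQ$ be an elliptic curve, $K$ an imaginary quadratic field and $p$ a good ordinary prime. The Birch and Swinnerton-Dyer formula for $E/K$ has two $p$-adic analogues. That of Mazur-Tate-Teitelbaum \cite{MTT} concerns the cyclotomic $\ZZ_p$-extension and modular symbols. That of Bertolini-Darmon \cite{BD96} concerns the anticyclotomic $\ZZ_p$-extension and Heegner or Gross points. The anticyclotomic height pairing is often degenerate, so the regulator must be built from the derived heights of \cite{BD95} or \cite[\S 11.5]{Nek}. Macias Castillo and Sano \cite{MS} recently showed that these two constructions agree up to sign.

Selmer complexes put both conjectures in the same form. Each $p$-adic $L$-function determines an element of the determinant of the Selmer complex of $E/K$, and its leading term is the derived regulator of that element. The Iwasawa main conjectures say that the element is a basis. This is what is used in \cite[\S 3.2]{MS} to construct Stark systems, and by Sano \cite{Sano} to prove the Bertolini-Darmon formula up to a $p$-adic unit. (See also \cite{AC}, and \cite{CS} for an equivariant approach over ring class fields.) A main conjecture says nothing about the unit. Nor do the classical special value formulas relate the two elements in rank at least two, since both sides of those formulas vanish.

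We address the following problems.
\begin{itemize}
\item[(a)] The exact comparison of the two elements.
\item[(b)] The relation between the two leading term conjectures.
\item[(c)] An exact anticyclotomic formula in rank two.
\end{itemize}
The results are described in \S\S \ref{s2}, \ref{s3} and \ref{s4}.

\subsection{A Gross-Zagier formula in arbitrary rank}\label{s2}

Let $N$ be the conductor of $E$ and $D$ the discriminant of $K$. Let $N^-$ be the part of $N$ supported on primes inert in $K$. We are in the {\it definite} case if $N^-$ has an odd number of prime factors, and in the {\it indefinite} case otherwise. The following is assumed throughout.

\begin{hypothesis}\label{hyp}\
\begin{itemize}
\item[(i)] $D<-4$, $(D,Np)=1$ and $N^-$ is square-free. In the definite case $N$ is square-free.
\item[(ii)] $p\geq 7$, $p\nmid N$ and $a_p(E)\not\equiv 0,\pm1 \pmod p$.
\item[(iii)] $G_\QQ\to \mathrm{Aut}(E[p])$ is surjective.
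\item[(iv)] $p\nmid (\ell^2-1)\ord_\ell(j_E)$ for every prime $\ell$ with $\ord_\ell(j_E)<0$.
\end{itemize}
\end{hypothesis}

For a curve without complex multiplication, (ii)--(iv) hold for a set of primes of density one. The prime $p$ may be split or inert in $K$.

Let $\cL^\cyc$ be the cyclotomic $p$-adic $L$-function of $E/K$. Let $\cL^\ac$ be $\theta\theta^\iota$ in the definite case and $y\otimes y^\iota$ in the indefinite case, where $\theta$ is the theta element of Gross points and $y$ is the $\Lambda$-adic Heegner class. (The normalizations are in \S \ref{sec L}.) They define elements $\fz^\cyc$ and $\fz^\ac$ of the determinants of the Selmer complexes over the two $\ZZ_p$-extensions. These specialize to
$$\fz_0^\cyc,\ \fz_0^\ac\in \QQ_p\otimes_{\ZZ_p}{\det}_{\ZZ_p}^{-1}(\widetilde{\rgamma}_f(K,T_p(E))).$$

\begin{theorem}[See Theorem \ref{main}]\label{thm1}
We have $\fz_0^\ac=\fz_0^\cyc$.
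\end{theorem}

Nothing is assumed about the rank, the Tate-Shafarevich group or the non-degeneracy of heights. For $N^-=1$, up to sign conventions, $\fz^\ac$ is the element $\fz_\infty^{\rm Hg}$ of \cite[\S 3.2]{MS}. Thus the Heegner point Stark system over $K$ is the Stark system given by the modular symbols of $E$ and of its twist $E^K$.

\begin{remark}
In rank one, Theorem \ref{thm1} is a form of Perrin-Riou's conjecture on Kato's zeta element, which was proved in \cite{BDV} and \cite{BSTW} with Beilinson-Flach elements. We use neither those results nor those elements. In higher rank, Kim \cite{Kim} compares the divisibility indices of Kolyvagin classes and of Kurihara numbers. For curves of rank two with complex multiplication, which Hypothesis \ref{hyp} excludes, see Calonge Fabregat \cite{Cal}.
\end{remark}

\begin{remark}
When $p$ splits in $K$ there is another approach, through the two-variable main conjecture (cf.\ \cite{SU}). In the definite case one restricts the two-variable $p$-adic $L$-function to the two lines. In the indefinite case one would use Howard's formula \cite{How05}, but this determines $\fz^\ac$ only if the $\Lambda$-adic cyclotomic height is non-zero, which is not known in general.
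\end{remark}

\subsection{Leading terms}\label{s3}

Let $\Reg^\cyc$ and $\Reg^\ac$ be the derived regulators of the two $\ZZ_p$-extensions, computed on the same basis of the Selmer group. They are non-zero by construction. Leading terms are denoted by an asterisk.

\begin{theorem}[See Theorem \ref{lead} and Corollary \ref{equiv}]\label{thm2}
We have
$$\frac{\cL^{\ac,\ast}}{\Reg^\ac}=\frac{\cL^{\cyc,\ast}}{\Reg^\cyc}\quad\text{in }\QQ_p^\times.$$
Consequently the leading term formula of Bertolini-Darmon holds for $E/K$ if and only if that of Mazur-Tate-Teitelbaum does, both being stated with derived regulators.
\end{theorem}

We do not prove either formula when $E$ or $E^K$ has rank at least two over $\QQ$, and we prove nothing about the non-degeneracy of the heights of $E$. What Theorem \ref{thm2} shows is that the anticyclotomic formulas, for all $K$, involve no unknown constants other than the cyclotomic ones.

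\subsection{An exact formula in rank two}\label{s4}

\begin{theorem}[See Theorem \ref{ranktwo}]\label{thm3}
Suppose that $L(E,s)$ and $L(E^K,s)$ both have simple zeros at $s=1$. Then the Bertolini-Darmon formula holds for $E/K$ with the analytic order of $\Sha(E/K)$. In particular, for points $P^\pm\in E(K)^\pm$ of infinite order we have
$$\frac{\theta^2}{\deg\psi}\equiv e_p^2\cdot\frac{\sqrt{|D|}\,L''(E/K,1)}{2\|f_E\|^2\langle P^+,P^+\rangle_\infty\langle P^-,P^-\rangle_\infty}\cdot\langle P^+,P^-\rangle_1^2 \pmod{I^3}.$$
\end{theorem}

Here $\deg\psi$ is the Petersson norm of the quaternionic form defining $\theta$, and $I$ is the augmentation ideal. The pairings are the N\'eron-Tate height and the anticyclotomic height over $K$. The factors $e_p$ and $\|f_E\|^2$ are defined in \S \ref{notation}. To our knowledge, at good primes this formula was previously known at most up to a unit.

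\subsection{The method}

Present the two-variable Selmer complex by a square matrix. The divisibilities given by Euler systems show that the quotient $U^\bullet$ of $\cL^\bullet$ by the determinant (or the adjugate) of this matrix is a bounded power series. We prove that $U^\bullet$ changes little when the newform is replaced by one of higher level that is congruent to it modulo a large power of $p$. So Theorem \ref{thm1} passes to $p$-adic limits of newforms, although the rank does not. We then approximate $E$ by newforms of Selmer rank at most one. In the indefinite case, one more level raising forces the cyclotomic height of the approximating form to be non-zero. For these forms the theorem is Gross's formula or Perrin-Riou's $p$-adic Gross-Zagier formula.

Lowering the Selmer rank by raising the level is an idea of Bertolini-Darmon \cite{BD05} and W.~Zhang \cite{Zhang}. They use primes inert in $K$, whereas we use split primes, so that the quaternion algebra never changes. The approximating forms come from the method of Ramakrishna \cite{Ram} and Khare-Ramakrishna \cite{KR}. Comparing imprimitive $L$-functions and Selmer groups of congruent forms goes back to Greenberg-Vatsal \cite{GV}.

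\subsection{Organization}

Selmer complexes are treated in \S \ref{sec sel}. In \S \ref{sec an} we define the $p$-adic $L$-functions, list the known results that we use and state the main theorem. It is proved in \S \ref{sec pf}. In \S \ref{sec der} we deduce Theorems \ref{thm2} and \ref{thm3}. Appendix \ref{app} contains the linear algebra.

\subsection{Notation}\label{notation}

We fix embeddings of $\overline\QQ$ into $\mathbb{C}$ and $\overline\QQ_p$. The first one trivializes $\ZZ_p(1)$ as a $\ZZ_p$-module. Let $\eta$ be the character of $K/\QQ$.

The symbol $\bullet$ stands for $\cyc$ or $\ac$. Let $\Gamma^\bullet$ be the Galois group of the corresponding $\ZZ_p$-extension of $K$, and put
$$\Lambda:=\ZZ_p[[\Gamma^\cyc\times\Gamma^\ac]],\qquad \Lambda^\bullet:=\ZZ_p[[\Gamma^\bullet]].$$
A superscript $\bullet$ denotes base change to $\Lambda^\bullet$, and a subscript $0$ denotes base change by the augmentation. Let $I=I^\bullet$ be the augmentation ideal of $\Lambda^\bullet[1/p]$, let $\iota$ be the involution inverting group elements, and let $\sigma_v\in\Lambda$ be the Frobenius at $v\nmid p$. Let $\cO^\bullet$ be the localization of $\Lambda^\bullet$ at $(p)$, and $\mu$ its valuation. For a matrix, $\mu$ is the least valuation of an entry. Note that
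\begin{equation}\label{gauss}
\Lambda^\bullet[1/p]\cap p^k\cO^\bullet=p^k\Lambda^\bullet\qquad(k\in\ZZ).
\end{equation}

For an ordinary newform $f$ of weight two and level $N_f$ with unit root $\alpha$, we put
$$e_p:=(1-\alpha^{-1})(1-\eta(p)\alpha^{-1}),\qquad \|f\|^2:=\int_{X_0(N_f)}|\omega_f\wedge\overline{\omega}_f|,\qquad \omega_f:=2\pi i f(z)dz.$$
The newform of $E$ is $f_E$.

\section{Selmer complexes}\label{sec sel}

\subsection{A class of newforms}

A prime $q$ is {\it auxiliary} if $q\nmid Np$, $q$ splits in $K$ and $q\not\equiv\pm1\pmod p$. A {\it level} is an integer of the form $NQ$, where $Q$ is a square-free product of auxiliary primes.

\begin{definition}
Let $\sN$ be the set of newforms $f$ of weight two and trivial character, with Fourier coefficients in $\ZZ_p$, such that $N_f$ is a level and the Galois lattice $T_f$ satisfies the following: $T_f/p\simeq E[p]$, and $T_f\simeq T_p(E)$ as representations of the inertia group at each $\ell\mid N$.
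\end{definition}

Let $f\in\sN$ and $T=T_f$. This lattice is unique up to scaling, and we equip it with a perfect alternating pairing $(\cdot,\cdot)_T$ with values in $\ZZ_p(1)$. The only quadratic subfield of $\QQ(E[p])$ is ramified at $p$, so $G_K$ maps onto $\mathrm{GL}_2(\FF_p)$, and hence onto $\mathrm{Aut}(T)$. At $p$ there is an exact sequence $0\to T^+\to T\to T^-\to0$, where $T^-$ is unramified with Frobenius eigenvalue $\alpha$. Since $\alpha^2\not\equiv1$, the module $T^-/p$ has no invariants over any $p$-extension of $K_v$, for $v\mid p$.

\subsection{Presentations and duality}

Let $M$ be a level divisible by $N_f$, and let $S$ be the set of places of $K$ dividing $Mp\infty$. With $\TT:=T\otimes\Lambda$ the usual deformation, we put
$$C_M(T):=\mathrm{Cone}\Big(\rgamma(G_{K,S},\TT)\to\bigoplus_{v\mid p}\rgamma(K_v,\TT^-)\Big)[-1],\qquad C(f):=C_{N_f}(T).$$
A {\it presentation} of a complex is an isomorphism in the derived category with $[\Lambda^d\xrightarrow{\Phi}\Lambda^d]$, placed in degrees one and two. We refer to it by the matrix $\Phi$.

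\begin{lemma}\label{lem sel}\
\begin{itemize}
\item[(i)] $C_M(T)$ has a presentation.
\item[(ii)] $\rgamma(K_v,\TT)$ is acyclic if $v\mid N$. It becomes acyclic over $\Lambda[1/p]$ if $v\mid N_f$, and over $\cO^\bullet$ if $v\mid M$.
\item[(iii)] Let $\Phi$ present $C(f)$. Then $C_M(T)$ has a block upper triangular presentation, whose first block is $\Phi$ and whose other diagonal blocks have determinants
$$P_v=(1-\alpha_q^{-1}\sigma_v^{\pm1})(1-\beta_q^{-1}\sigma_v^{\pm1})\qquad(v\mid q,\ q\mid M/N_f).$$
Here $\alpha_q,\beta_q$ are the roots of $X^2-a_q(f)X+q$, and the sign depends only on the convention for $\TT$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The complex is perfect, and its Euler characteristic is $-2+\sum_{v\mid p}[K_v:\QQ_p]=0$. Its reduction modulo the maximal ideal is acyclic outside degrees one and two, because $H^0(K,E[p])=0$ and $H^2(K_v,T^-/p)=0$.

(ii) If $v\mid N$, then $E(K_v)[p]=0$ by Hypothesis \ref{hyp}. Local duality and the Euler characteristic formula show that $\rgamma(K_v,E[p])$ is acyclic, and Nakayama's lemma applies. If $v\mid q$ and $q\mid N_f/N$, then Frobenius acts on the two inertia cohomology groups of $T[1/p]$ by $a_q(f)q^{\pm1}$. These numbers are not congruent to $1$, so the $1-a_q(f)q^{\pm1}\sigma$ are units for every group element $\sigma$. Finally, if $v$ is split over $\QQ$, then $\sigma_v$ has infinite order in $\Gamma^\bullet$. The cohomology of $\rgamma(K_v,\TT^\bullet)$ is then finitely generated over $\ZZ_p$.

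(iii) The cone of $C(f)\to C_M(T)$ is the sum over $v\mid M/N_f$ of the complexes $[\TT(-1)\xrightarrow{1-\Fr_v}\TT(-1)]$ in degrees one and two (see \cite[\S 7.8]{Nek}).
\end{proof}

In particular $C(f_E)$ is Nekov\'a\v{r}'s Selmer complex. In general, the dual of $C_M(T)$ is the complex with zero local conditions at $v\mid M$ (see \cite[\S 6.3]{Nek}). So by (ii), $C_M(T)$ is self-dual over each of the rings
$$R=\cO^\bullet,\ \cO^\bullet/p^k,\qquad\text{and, if $M=N_f$,}\qquad R=\Lambda^\bullet[1/p],\ \QQ_p.$$
We obtain pairings
\begin{equation}\label{dual}
\langle\cdot,\cdot\rangle: H^2(C_M(T)_R)\times H^1(C_M(T)_R)\to R,
\end{equation}
linear in the first variable and $\iota$-linear in the second. They are compatible with base change and with enlarging $M$. Over $\cO^\bullet/p^k$ they depend only on $T/p^k$ and its alternating form.

\subsection{Residual Selmer groups}

Let $q$ be an auxiliary prime such that $\Fr_q$ has the eigenvalue $1$ on $E[p]$. For $v\mid q$ we have $E[p]=\ZZ/p\oplus\mu_p$ over $K_v$. So $H^1(K_v,E[p])$ is a hyperbolic plane for the symmetric Tate pairing, and its two isotropic lines are the unramified line and $H^1(K_v,\mu_p)$.

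For a square-free product $Q$ of such primes, let $\Sel(Q)\subset H^1(K,E[p])$ be obtained from the $p$-Selmer group of $E/K$ by changing the local condition to $H^1(K_v,\mu_p)$ at all $v\mid Q$. For $f\in\sN$, let $Q_f$ be the product of the $q\mid N_f/N$ with $a_q(f)=1$. We put
$$s^\pm(f):=\dim_{\FF_p}\Sel(Q_f)^\pm,$$
where the sign refers to the action of $\Gal(K/\QQ)$.

\begin{lemma}\label{lem res}\
\begin{itemize}
\item[(i)] For $q\nmid Q$ as above, $\dim\Sel(Qq)^\pm-\dim\Sel(Q)^\pm$ equals $-1$ if $\Sel(Q)^\pm$ has non-zero localization at $q$, and equals $1$ otherwise.
\item[(ii)] $s^+(f)+s^-(f)$ is even in the definite case and odd in the indefinite case.
\item[(iii)] If $s^\pm(f)=0$, then $H^1(C(f)_0)^\pm=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) All local conditions are self-dual. By global duality, the $\pm$-part of the Selmer group relaxed at $q$ has isotropic image of dimension one in $H^1(K_v,E[p])$. This image is one of the two lines above, which gives the two cases.

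(ii) By (i) we may take $f=f_E$. The claim then follows from the Cassels-Tate pairing and the $p$-parity theorem \cite{DD}.

(iii) The groups $H^1(G_{K,S},T)$ and $H^1(K_v,T^-)$ are torsion-free, and $H^1(C(f)_0)$ is the kernel of the map between them. Hence $H^1(C(f)_0)/p$ injects into $H^1(K,E[p])$. We check that the image lies in $\Sel(Q_f)$. At $v\mid p$ the Kummer condition is $H^1(K_v,T^+/p)$, as $p$ is non-anomalous. At $v\mid N_f/Q_f$ the group $H^1(K_v,E[p])$ vanishes. At $v\mid Q_f$, $T$ is an extension of $\ZZ_p$ by $\ZZ_p(1)$. The group $H^1(K_v,T)$ is finite by Lemma \ref{lem sel}(ii), and $H^1(K_v,\ZZ_p)$ is torsion-free. So every class comes from $H^1(K_v,\ZZ_p(1))$.
\end{proof}

\section{$p$-adic $L$-functions}\label{sec an}

\subsection{Hecke modules}

Let $M$ be a level. Consider the $\ZZ_p$-algebra generated by all $T_\ell$ and $U_\ell$ acting on $S_2(\Gamma_0(M))$, and let $\fh(M)$ be the product of its local factors with residual representation $E[p]$. Let $H(M)$ be the corresponding summand of $T_p(J_0(M))=H_1(X_0(M),\ZZ_p)$.

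Take an Eichler order of level $M/N^-$ in the quaternion algebra of discriminant $N^-$. In the indefinite case, let $J(M)$ be the $\fh(M)$-summand of the Tate module of the Jacobian of its Shimura curve. In the definite case, let $J(M)$ be the $\fh(M)$-summand of the free $\ZZ_p$-module on its ideal classes.

These modules carry pairings $(\cdot,\cdot)$, namely the Weil pairing, or the diagonal pairing with $(x,x)=\frac12\#\mathrm{Aut}(x)$. We put
$$[x,x']:=(x,w_{M/N^-}x'),$$
where $w$ denotes the Atkin-Lehner involution. Since $E[p]$ is ramified at the primes dividing $N^-$, all forms belonging to $\fh(M)$ are new at those primes. Hence $\fh(M)$ acts faithfully on both modules, by operators that are self-adjoint for $[\cdot,\cdot]$.

Let $f\in\sN$ with $N_f\mid M$. Suppose that for each $q\mid M/N_f$ one root $\alpha_q$ of $X^2-a_q(f)X+q$ is congruent to $\pm1$ modulo $p$. The other root is congruent to $\pm q$, so $\alpha_q\in\ZZ_p$. Let $\lambda=\lambda_{f,M}:\fh(M)\to\ZZ_p$ be the character of the stabilization of $f$ with $\lambda(U_q)=\alpha_q$. It is cut out by an idempotent $\varepsilon\in\fh(M)[1/p]$.

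A {\it parametrization} of level $M$ is a non-zero Galois equivariant map $\phi:H(M)\to T$ with $\phi t=\lambda(t)\phi$ for all $t\in\fh(M)$. Let $\psi$ be a map with the same properties from $J(M)$ to $T$, or to $\ZZ_p$ in the definite case. Both maps are unique up to scalars. Define $d(\phi),d(\psi)\in\QQ_p^\times$ by
$$(\phi x,\phi x')_T=d(\phi)[\varepsilon x,x'],\qquad (\psi x,\psi x')_T=d(\psi)[\varepsilon x,x'].$$
In the definite case the second left-hand side means the product in $\ZZ_p$.

If $M=N_f$, define $\deg\phi$ and $\deg\psi$ in the same way, using $(\cdot,\cdot)$ in place of $[\cdot,\cdot]$. The involution $w_{M/N^-}$ has the same eigenvalue on the $f$-parts of both modules, so $d(\phi)/d(\psi)=\deg\phi/\deg\psi$.

\subsection{Definitions}\label{sec L}

As $E[p]$ is irreducible, the paths $\{\infty,x\}$ with $x\in\QQ$ define elements of $H(M)$. Put
$$\Theta(\phi):=\lim_n\sum_{a\in(\ZZ/p^n)^\times}\alpha^{-n}\phi\big(\{\infty,a/p^n\}-\alpha^{-1}\{\infty,a/p^{n-1}\}\big)\otimes\sigma_a\in T\otimes\Lambda^\cyc,$$
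where $\sigma_a$ acts on $\mu_{p^n}$ by $a$. Define $\Theta_\eta(\phi)$ by the same formula, with $\sum_{b\bmod D}\eta(b)\{\infty,x+b/|D|\}$ in place of $\{\infty,x\}$ and $\eta(p)\alpha$ in place of $\alpha$. We set
$$\cL^\cyc(\phi):=\pm\tfrac12(\Theta(\phi),\Theta_\eta(\phi))_T\in\Lambda^\cyc.$$
By Birch's formula for twists and Riemann's bilinear relation, the sign can be fixed once and for all so that, for $M=N_f$,
\begin{equation}\label{cycnorm}
\cL^\cyc(\phi)=\deg\phi\cdot L_p(f/K).
\end{equation}
Here $L_p(f/K)$ is the product of the Mazur-Swinnerton-Dyer $p$-adic $L$-functions of $f$ and $f\otimes\eta$, formed with periods whose product is $\|f\|^2/\sqrt{|D|}$.

Let $(x_n)_{n\geq0}$ be a compatible sequence of Heegner or Gross points of conductor $p^n$, as in \cite[\S 2]{BD96}. Apply $\psi$ to the divisors $\alpha^{-n}(x_n-\alpha^{-1}x_{n-1})$, through the Kummer map in the indefinite case. (The degree of a divisor is Eisenstein, so it plays no role.) The norm relations show that we obtain
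$$y(\psi)\in H^1(C_M(T)^\ac)\quad\text{or}\quad\theta(\psi)\in\Lambda^\ac,$$
and that the specialization at the trivial character is $e_p\psi(x_K)$. Here $x_K$ is the sum of the conjugates of $x_0$. We set
$$\cL^\ac(\phi):=\frac{d(\phi)}{d(\psi)}\cdot\begin{cases}\theta(\psi)\theta(\psi)^\iota&\text{in the definite case,}\\ y(\psi)\otimes y(\psi)^\iota&\text{in the indefinite case.}\end{cases}$$
This does not depend on $\psi$. We regard $y\otimes y^\iota$ as the map $H^2\to H^1$ given by $z\mapsto\langle z,y\rangle y$. A presentation turns it into a $d\times d$ matrix over $\cO^\ac$.

\begin{lemma}\label{lem cong}\
\begin{itemize}
\item[(i)] $\mu(\cL^\bullet(\phi))\geq0$.
\item[(ii)] Let $g\in\sN$ have level $M$, and suppose $\lambda_{g,M}\equiv\lambda_{f,M}\pmod{p^k}$. Then there are a parametrization $\phi':H(M)\to T_g$, an alternating form on $T_g$, and presentations $\Phi_1$ of $C_M(T)$ and $\Phi_2$ of $C(g)$, such that
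$$\Phi_1\equiv\Phi_2\quad\text{and}\quad\cL^\bullet(\phi)\equiv\cL^\bullet(\phi')\pmod{p^k}.$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $\fh$, $H$ and $J$ be the localizations at the maximal ideal of $\lambda$. The module $H$ is free of rank two over $\fh$ by \cite[Theorem 2.1]{Wiles}. The module $J$ is free of rank two by \cite[Corollary 8.11]{Helm}, or of rank one by \cite[Theorem 6.2]{PW}. These results apply because $E[p]$ is ramified at all primes dividing $N^-$. Let $h^+,h^-$ be a basis of $H$. Since $[\cdot,\cdot]$ is perfect and alternating, $t\mapsto[th^+,h^-]$ is an $\fh$-basis of $\Hom(\fh,\ZZ_p)$.

In the indefinite case, Carayol's theorem \cite{Car} gives an isomorphism $j:H\to J$ of $\fh[G_\QQ]$-modules. There is $b\in\fh$ with $[jx,jx']=[bx,x']$. Taking $\psi:=\phi j^{-1}$, we get
$$d(\phi)/d(\psi)=\lambda(b).$$
In the definite case, let $e$ be a basis of $J$. There is $b\in\fh$ with $[te,e]=[tbh^+,h^-]$ for all $t$. Taking $\psi(te):=\lambda(t)$, we get
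$$d(\phi)/d(\psi)=\lambda(b)(\phi h^+,\phi h^-)_T.$$
This proves (i). Note that $j$, $e$ and $b$ do not depend on $\lambda$.

For (ii), identify $T$ with $H\otimes_{\lambda_{f,M}}\ZZ_p$ and $T_g$ with $H\otimes_{\lambda_{g,M}}\ZZ_p$, so that $T/p^k=T_g/p^k$. Then $\phi$ is $a$ times the projection, for some non-zero $a\in\ZZ_p$. Let $\phi'$ be $a$ times the projection to $T_g$, and choose the form on $T_g$ congruent to that on $T$. The ordinary filtrations and the unit roots agree modulo $p^k$. Hence so do the Selmer complexes, and Lemma \ref{lem pres}(ii) provides $\Phi_1$ and $\Phi_2$.

With the above choices of $\psi$, each of $\Theta$, $\Theta_\eta$, $\theta$, $d(\phi)/d(\psi)$ and the pairing (\ref{dual}) is the same modulo $p^k$ for $\phi$ and $\phi'$. So is the class $y$ in $H^1(G_{K,S},\TT^\ac/p^k)$. This group contains $H^1(C_M(T)^\ac/p^k)$, which is a submodule of $(\Lambda^\ac/p^k)^d$. The congruence follows.
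\end{proof}

\subsection{Known results}

In this subsection $M=N_f$ and $\Phi$ presents $C(f)$. We put
$$\Delta^\cyc(\Phi):=\det\Phi^\cyc,\qquad\Delta^\ac(\Phi):=\begin{cases}\det\Phi^\ac&\text{in the definite case,}\\ \adj\Phi^\ac&\text{in the indefinite case.}\end{cases}$$

\begin{proposition}\label{prop div}
We have $\Delta^\bullet(\Phi)\neq0$ and
$$\cL^\bullet(\phi)=U^\bullet\cdot\Delta^\bullet(\Phi)\quad\text{with }U^\bullet\in\Lambda^\bullet[1/p].$$
In the indefinite case $\det\Phi^\ac=0$.
\end{proposition}

\begin{proof}
We work over the principal ideal domain $\Lambda^\bullet[1/p]$. By duality and Lemma \ref{lem sel}(ii), $H^2=H^2(C(f)^\bullet)$ is the dual of the Selmer group of $f$ over the $\ZZ_p$-extension, up to $\iota$. Similarly $H^1$ is the compact Selmer group. We use the following theorems.
\begin{itemize}
\item[(a)] For $\bullet=\cyc$, the module $H^2$ is torsion and its characteristic ideal contains $L_p(f/K)$. This is \cite[Theorem 17.4]{Kato} for $f$ and $f\otimes\eta$.
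\item[(b)] For $\bullet=\ac$ in the definite case, $\theta\neq0$ by \cite{Vat}. The module $H^2$ is torsion and its characteristic ideal contains $\theta\theta^\iota$. This is the theorem of \cite{BD05}, extended to non-minimal square-free levels in \cite[\S 4]{PW} and \cite{KPW}.
\item[(c)] For $\bullet=\ac$ in the indefinite case, $y\neq0$ by \cite{CV}. The modules $H^1$ and $H^2$ have rank one. The characteristic ideal $(\chi)$ of $H^2_{\rm tors}$ is $\iota$-stable and divides the square of that of $H^1/(y)$. See \cite[Theorem B]{How04} and \cite[Theorem B]{Fou}.
\end{itemize}
The ideals generated by the $p$-adic $L$-functions are $\iota$-stable, so (a) and (b) give the claim in those cases. In case (c), let $x$ generate $H^1$ and write $y=ax$. By duality, $x\otimes x^\iota$ generates $\Hom(H^2,H^1)$. The Smith normal form shows that $\adj\Phi^\ac$ is $\chi$ times a generator. Since $\chi$ divides both $a^2$ and $(a^\iota)^2$, it divides $aa^\iota$.
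\end{proof}

\begin{remark}
Howard states (c) assuming that $p$ is prime to the class number of $K$ and to the degree of a polarization. The second assumption serves to make $T$ self-dual, which it is here. For the removal of the first, see \cite{Fou} and \cite[\S 4.1]{CGLS}.
\end{remark}

Let $\beta:H^1(C(f)_0)\to H^2(C(f)_0)\otimes I/I^2$ be the cyclotomic Bockstein map, which is induced by $\Phi^\cyc-\Phi_0$. Then $\langle\beta x,x'\rangle$ is the canonical cyclotomic height, up to a universal sign \cite[\S 11.3]{Nek}. We fix the sign of (\ref{dual}) once and for all so that it is the height appearing in the $p$-adic Gross-Zagier formula.

\begin{proposition}\label{prop gz}\
\begin{itemize}
\item[(i)] In the definite case, $\cL^\cyc(\phi)_0=\cL^\ac(\phi)_0$.
\item[(ii)] In the indefinite case, $\cL^\cyc(\phi)\equiv\tr(\cL^\ac(\phi)_0\circ\beta)\pmod{I^2}$.
\end{itemize}
\end{proposition}

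\begin{proof}
The formulas of Gross-Waldspurger and Gross-Zagier-Zhang, in the form \cite[Theorems 1.2 and 1.5]{CST}, state in the two cases that
\begin{equation}\label{GZ}
\frac{\sqrt{|D|}L(f/K,1)}{\|f\|^2}=\frac{\psi(x_K)^2}{\deg\psi},\qquad\frac{\sqrt{|D|}L'(f/K,1)}{\|f\|^2}=\langle\varepsilon x_K,\varepsilon x_K\rangle_\infty.
\end{equation}
Heights are taken over $K$. By (\ref{cycnorm}), the first formula gives (i), and (ii) is the assertion
\begin{equation}\label{pGZ}
L_p(f/K)\equiv e_p^2\langle\varepsilon x_K,\varepsilon x_K\rangle_p\pmod{I^2}.
\end{equation}
If all primes dividing $2N_fp$ split in $K$, this is \cite[Th\'eor\`eme 1.3]{PR}.

The general case follows by a standard change of field (cf.\ \cite{Kob}). Let $h\in\{f,f\otimes\eta\}$ have root number $-1$. By \cite{FH} there is an imaginary quadratic field $K'$, split at the primes dividing $2N_hp$, such that the twist of $h$ by $K'$ has non-zero central value. Apply (\ref{GZ}) and (\ref{pGZ}) to $(h,K')$. If $L'(h,1)=0$, we get $L_p(h)\in I^2$, and both sides of (\ref{pGZ}) vanish for $(f,K)$. Otherwise the $h$-part of the Mordell-Weil group is spanned by one point $P$, by \cite{KL}, and we get
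$$L_p(h)\equiv(1-\alpha_h^{-1})^2\frac{L'(h,1)}{\Omega_h\langle P,P\rangle_\infty}\langle P,P\rangle_p\pmod{I^2}.$$
Here $\Omega_h$ is the period used in $L_p(h)$. Multiplying by the value of the $p$-adic $L$-function of $h\otimes\eta$ and using (\ref{GZ}) for $(f,K)$, we obtain (\ref{pGZ}).
\end{proof}

\subsection{Statement}

Let $\mathfrak b_\Phi$ be the basis of $\det_\Lambda^{-1}(C(f))$ given by the presentation, and put $\fz^\bullet:=U^\bullet\mathfrak b_\Phi^\bullet$. By Lemma \ref{lem pres}(i), this does not depend on $\Phi$.

\begin{theorem}\label{main}
For every $f\in\sN$ we have $U_0^\cyc=U_0^\ac$, that is, $\fz_0^\cyc=\fz_0^\ac$.
\end{theorem}

Rescaling $\phi$ or $(\cdot,\cdot)_T$ multiplies both sides by the same number. So the assertion depends only on $f$.

\section{Proof of Theorem \ref{main}}\label{sec pf}

We call $g\in\sN$ a {\it $k$-neighbour} of $f\in\sN$ if $N_f\mid N_g$ and $T_g/p^k\simeq T_f/p^k$. In \S\S \ref{step1} and \ref{step2} we show that the theorem passes from neighbours to $f$. In \S \ref{step3} we construct neighbours, and in \S \ref{step4} we conclude.

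\subsection{Stabilization}\label{step1}

Let $\phi$ be a parametrization of level $M$. Let $q\nmid M$ be an auxiliary prime with $\alpha_q\equiv\pm1\pmod p$, and let $\fq\mid q$. Let $\delta_1,\delta_q$ be the degeneracy maps from level $Mq$ to level $M$. On both $H$ and $J$ we put
$$s:=\delta_{1\ast}-\alpha_q^{-1}\delta_{q\ast}.$$

\begin{lemma}\label{lem stab}
The map $\phi s$ is a parametrization of level $Mq$, and
\begin{align*}
\cL^\cyc(\phi s)&=(1-\alpha_q^{-1}\sigma_\fq^{-1})^2\cL^\cyc(\phi),\\
\cL^\ac(\phi s)&=(1-\alpha_q^{-1}\sigma_\fq)(1-\alpha_q^{-1}\sigma_\fq^{-1})\cL^\ac(\phi).
\end{align*}
\end{lemma}

\begin{proof}
Let $\varepsilon$ and $\varepsilon'$ be the idempotents at levels $M$ and $Mq$. The following computation is the same for $H$ and $J$. The relations $\delta_{1\ast}U_q=T_q\delta_{1\ast}-\delta_{q\ast}$ and $\delta_{q\ast}U_q=q\delta_{1\ast}$ give $\varepsilon sU_q=\alpha_q\varepsilon s$. The adjoint of $s$ for $[\cdot,\cdot]$ is $s^\dagger=\delta_q^\ast-\alpha_q^{-1}\delta_1^\ast$, and
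$$ss^\dagger=(1+\alpha_q^{-2})T_q-2\alpha_q^{-1}(q+1).$$
On the image of $\varepsilon$ this is the scalar $c=\alpha_q^{-3}(\alpha_q^2-1)(\alpha_q^2-q)$. We have $c\neq0$, since $|\alpha_q|=\sqrt q$ and $\alpha_q^2\equiv1\not\equiv q$. The images of $\varepsilon$ and $\varepsilon'$ have the same dimension, so $s^\dagger\varepsilon s=c\varepsilon'$. Therefore $\phi s$ and $\psi s$ are non-zero, with $d(\phi s)=c\,d(\phi)$ and $d(\psi s)=c\,d(\psi)$. In particular the ratio $d(\phi)/d(\psi)$ is unchanged.

The map $\delta_q$ sends $\{\infty,x\}$ to $\{\infty,qx\}$, and $\eta(q)=1$. So $\Theta$ and $\Theta_\eta$ are both multiplied by $1-\alpha_q^{-1}\sigma_\fq^{-1}$. The two degeneracy maps send a Heegner or Gross point of level $Mq$, oriented at $q$ by $\fq$, to $x_n$ and $\sigma_\fq^{\pm1}x_n$. So $y$ or $\theta$ is multiplied by $1-\alpha_q^{-1}\sigma_\fq^{\pm1}$.
\end{proof}

\subsection{Passage to the limit}\label{step2}

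\begin{proposition}\label{prop limit}
If $f$ has $k$-neighbours satisfying Theorem \ref{main} for arbitrarily large $k$, then $f$ satisfies Theorem \ref{main}.
\end{proposition}

\begin{proof}
Fix $\phi$ and $\Phi$ for $f$, and let $U_f^\bullet$ be as in Proposition \ref{prop div}. Let $m$ be the larger of the two numbers $\mu(\Delta^\bullet(\Phi))$. By Lemma \ref{lem cong}(i) we have $\mu(U_f^\bullet)\geq-m$.

Let $g$ be a $k$-neighbour with $k>m$, and put $M:=N_g$. For $q\mid M/N_f$ the eigenvalues of $\Fr_q$ on $T_f/p^k$ are $\epsilon_q$ and $\epsilon_qq$, where $\epsilon_q=a_q(g)=\pm1$. So $\lambda_{f,M}$ is defined and $\alpha_q\equiv\epsilon_q\pmod{p^k}$. We have $\lambda_{f,M}\equiv\lambda_{g,M}\pmod{p^k}$. Indeed, the values on $T_\ell$ are read from $T_f/p^k$, through the unit root if $\ell=p$. The values on $U_\ell$ for $\ell\mid N_f$ lie in $\{0,\pm1\}$ and are determined by $E[p]$.

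Let $\phi_M$ be obtained by applying Lemma \ref{lem stab} at each $q\mid M/N_f$, so that $\cL^\bullet(\phi_M)=e^\bullet\cL^\bullet(\phi)$ for the product $e^\bullet$ of the factors in that lemma. Let $\phi'$, $\Phi_1$ and $\Phi_2$ be given by Lemma \ref{lem cong}(ii) for $\phi_M$, and use $\phi'$ and $\Phi_2$ to define $U_g^\bullet$.

By Lemmas \ref{lem sel}(iii) and \ref{lem pres}(i), there is a single element $P=w\prod_vP_v\in\Lambda$, with $w\in\Lambda^\times$, such that
$$\Delta^\bullet(\Phi_1)=P^\bullet\Delta^\bullet(\Phi)$$
for both values of $\bullet$. In the indefinite case this is an equality of maps $H^2\to H^1$ over $\cO^\ac$. It follows from the formula for the adjugate of a block triangular matrix, as $\det\Phi^\ac=0$. Since $P^\bullet$ is a unit of $\cO^\bullet$, we get $\mu(\Delta^\bullet(\Phi_2))=\mu(\Delta^\bullet(\Phi_1))\leq m$.

We have $\sigma_{\bar\fq}=\sigma_\fq$ in $\Gamma^\cyc$ and $\sigma_{\bar\fq}=\sigma_\fq^{-1}$ in $\Gamma^\ac$. Also $(1-\epsilon_q\sigma)^2=\sigma^2(1-\epsilon_q\sigma^{-1})^2$, and the factors $1-\beta_q^{-1}\sigma_v^{\pm1}$ are units of $\Lambda$. Hence there are units $u^\bullet$ of $\Lambda^\bullet$ such that
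$$e^\bullet\equiv u^\bullet P^\bullet\pmod{p^k},\qquad u_0^\cyc=u_0^\ac=w_0^{-1}\prod_{q\mid M/N_f}(1-\beta_q^{-1})^{-2}.$$
Modulo $p^{k-m}\cO^\bullet$ we now have
$$U_g^\bullet\Delta^\bullet(\Phi_2)=\cL^\bullet(\phi')\equiv e^\bullet U_f^\bullet\Delta^\bullet(\Phi)\equiv u^\bullet U_f^\bullet\Delta^\bullet(\Phi_1)\equiv u^\bullet U_f^\bullet\Delta^\bullet(\Phi_2).$$
So $\mu(U_g^\bullet-u^\bullet U_f^\bullet)\geq k-2m$. Both terms lie in $\Lambda^\bullet[1/p]$ by Proposition \ref{prop div}, and (\ref{gauss}) gives
$$U_g^\bullet-u^\bullet U_f^\bullet\in p^{k-2m}\Lambda^\bullet.$$
We may therefore specialize at the trivial character. If $g$ satisfies the theorem, we find that $U_{f,0}^\cyc\equiv U_{f,0}^\ac\pmod{p^{k-2m}}$. As $m$ depends only on $f$ and $\Phi$, the claim follows.
\end{proof}

\subsection{Construction of neighbours}\label{step3}

\begin{proposition}\label{prop nb}
Let $f\in\sN$ and $k\geq2$. Then $f$ has a $k$-neighbour $g$ such that $Q_g/Q_f$ is a prime which is a primitive root modulo $p^2$, and
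$$s^\pm(g)=|s^\pm(f)-1|.$$
\end{proposition}

\begin{proof}
Put $L:=K(T_f/p^k)$, so that $\Gal(L/K)=\mathrm{GL}_2(\ZZ/p^k)$. Let $a$ be a primitive root modulo $p^2$. Choose $\sigma_+,\sigma_-\in G_K$ acting on $T_f$ as $\mathrm{diag}(a,1)$ and $-\mathrm{diag}(a,1)$.

We first choose the prime $q=Q_g/Q_f$. Pick a non-zero class in each non-zero eigenspace of $\Sel(Q_f)$. These classes are linearly independent, and remain so on $G_L$ because $-1\in\Gal(L/K)$. As $E[p]$ is absolutely irreducible, together they map $G_L$ onto a product of copies of $E[p]$. So for some $\tau\in G_L$ all their values at $\tau\sigma_+$ are non-zero in $E[p]/(\sigma_+-1)$. By the Chebotarev density theorem there is an auxiliary prime $q\nmid N_f$, with Frobenius $\sigma_+$ in $L$, at which all the chosen classes are non-zero. We have $q\equiv a\pmod{p^k}$. Lemma \ref{lem res}(i) gives $\dim\Sel(Q_fq)^\pm=|s^\pm(f)-1|$.

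Consider deformations of $E[p]$ with cyclotomic determinant $\chi_\cyc$, unramified outside $N_fqp$, subject to the following conditions.
\begin{itemize}
\item At $p$ they are flat.
\item At $\ell\mid N$ they agree with $T_p(E)$ on the inertia group.
\item At $\ell\mid qN_f/N$ they have the form $\left(\begin{smallmatrix}\chi_\cyc&\ast\\0&1\end{smallmatrix}\right)$, twisted by the unramified character with value $\epsilon_\ell$. Here $\epsilon_q=1$, and $\epsilon_\ell=a_\ell(f)$ for the other $\ell$.
\end{itemize}
The second condition is the minimally ramified one, by Hypothesis \ref{hyp}(iv). Put $W:=\mathrm{ad}^0E[p]$. Each local condition is smooth. Its tangent space has dimension $\dim H^0(\QQ_\ell,W)$, plus one if $\ell=p$ (see \cite{Ram} and \cite[\S 1]{Tay}). For the third condition the tangent space is a complement of the unramified line. By Wiles's formula, the Selmer group in $H^1(\QQ,W)$ and the dual Selmer group in $H^1(\QQ,W(1))$ have the same dimension. Note that $T_f/p^k$ is a deformation of this type.

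Suppose that these two groups contain non-zero classes $c$ and $c'$. Since $p\geq7$, we have $H^i(\mathrm{SL}_2(\ZZ/p^k),W)=0$ for $i=0,1$, so $c$ and $c'$ remain non-zero on $G_L$. The modules $W$ and $W(1)$ are irreducible and not isomorphic. Hence $(c,c')$ maps $G_L$ onto $W\oplus W(1)$. Both modules have one-dimensional coinvariants under $\sigma_-$. As before, we find a new auxiliary prime $\ell$, with Frobenius $\sigma_-$ in $L$, at which $c$ and $c'$ are both non-zero.

Impose the third condition at $\ell$ with $\epsilon_\ell=-1$. It is satisfied by $T_f/p^k$. Since $c'$ is non-zero at $\ell$, relaxing the condition at $\ell$ does not enlarge the Selmer group. The new Selmer group is therefore the kernel of localization at $\ell$ on the old one, and it does not contain $c$.

After finitely many steps both groups vanish, and the universal deformation ring is $\ZZ_p$. By universality the resulting lattice $T'$ satisfies $T'/p^k\simeq T_f/p^k$. By \cite{Wiles} and \cite{Dia}, it is $T_g$ for a newform $g$ of weight two and level prime to $p$. It is ramified at every prime where the third condition was imposed, since Frobenius eigenvalues $\epsilon_\ell$ and $\epsilon_\ell\ell$ would contradict the Ramanujan bound. By local-global compatibility $g\in\sN$, $N_f\mid N_g$ and $Q_g=Q_fq$.
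\end{proof}

\subsection{Completion of the proof}\label{step4}

\begin{lemma}\label{lem base}
Theorem \ref{main} holds for $f$ if $\Delta^\cyc(\Phi)\notin I$ in the definite case, or if $\Delta^\cyc(\Phi)\notin I^2$ in the indefinite case.
\end{lemma}

\begin{proof}
In the definite case, Proposition \ref{prop gz}(i) reads $U_0^\cyc\det\Phi_0=U_0^\ac\det\Phi_0$, and $\det\Phi_0\neq0$. In the indefinite case $\det\Phi_0=0$, so Jacobi's formula gives
$$\Delta^\cyc(\Phi)\equiv\tr(\adj\Phi_0\circ\beta)\pmod{I^2}.$$
As $\cL^\ac(\phi)_0=U_0^\ac\adj\Phi_0$, Proposition \ref{prop gz}(ii) reads $U_0^\cyc\Delta^\cyc(\Phi)\equiv U_0^\ac\Delta^\cyc(\Phi)\pmod{I^2}$.
\end{proof}

\begin{lemma}\label{lem one}
Theorem \ref{main} holds for $f$ if $s^+(f)+s^-(f)\leq1$.
\end{lemma}

\begin{proof}
If the sum is zero, we are in the definite case and $\det\Phi_0\neq0$, by Lemma \ref{lem res}. So Lemma \ref{lem base} applies.

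Suppose that $s^\epsilon(f)=1$ and $s^{-\epsilon}(f)=0$, so that we are in the indefinite case. The complex $C(f)^\cyc$ is the sum of its two eigenspaces for $\Gal(K/\QQ)$. Accordingly $\Delta^\cyc=\Delta_f^+\Delta_f^-$ up to a unit, where $\Delta_f^\pm$ are the determinants of presentations of the summands. By Lemma \ref{lem res}(iii) we have $\Delta^{-\epsilon}_{f,0}\neq0$.

Take $k\geq2$ with $k>\ord_p(\Delta^{-\epsilon}_{f,0})$. Let $g$ be as in Proposition \ref{prop nb}, and let $\fq\mid Q_g/Q_f$. Then $s^\epsilon(g)=0$, so $\Delta^\epsilon_{g,0}\neq0$. The proofs of Lemmas \ref{lem sel}(iii) and \ref{lem pres} apply to each eigenspace, with one factor $P_v$ for each rational prime. This factor is a unit when $a_q(g)=-1$. Hence
$$\Delta_g^{-\epsilon}\equiv(\text{unit})\cdot(1-\sigma_\fq)\Delta_f^{-\epsilon}\pmod{p^k}.$$
Since $\sigma_\fq$ generates $\Gamma^\cyc$, the linear coefficient of the right-hand side is non-zero modulo $p^k$. Therefore $\Delta_g^+\Delta_g^-\notin I^2$, and $g$ satisfies the theorem by Lemma \ref{lem base}. Now apply Proposition \ref{prop limit}.
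\end{proof}

Let $f\in\sN$ be arbitrary. By Propositions \ref{prop limit} and \ref{prop nb}, the theorem holds for all forms with invariants $(s^+,s^-)$ if it holds for all forms with invariants $(|s^+-1|,|s^--1|)$. This operation lowers $\max(s^+,s^-)$ when that maximum is at least two, and it sends $(1,1)$ to $(0,0)$. After finitely many steps Lemma \ref{lem one} applies. This proves Theorem \ref{main}. \qed

\section{Derived $p$-adic regulators}\label{sec der}

We now take $f=f_E$ and $T=T_p(E)$ with the Weil pairing. Let $\phi$ be induced by a modular parametrization $X_0(N)\to E$ with Manin constant $c_\phi$. Then $\deg\phi$ is its degree.

\subsection{Leading terms}\label{sec lead}

Put $\cS:=\QQ_p\otimes\varprojlim_n\Sel_{p^n}(E/K)=H^1(C(f)_0)[1/p]$ and $r:=\dim\cS$. Fix a non-zero $\omega\in\bigwedge^r\cS$, with $\omega=1$ if $r=0$.

For each $\bullet$, let $\cS^{(k)}$ be the space of $x\in\cS$ having a lift $\widetilde x$ with $\Phi^\bullet\widetilde x\equiv0\pmod{I^k}$. The $k$-th derived height on $\cS^{(k)}$ is
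$$\langle x,x'\rangle_k:=\langle\Phi^\bullet\widetilde x\bmod I^{k+1},x'\rangle\in I^k/I^{k+1}.$$
This is Nekov\'a\v{r}'s pairing, which agrees up to sign with that of Bertolini-Darmon for $k<p$ by \cite[\S 4]{MS}.

Choose a basis $x_1,\dots,x_r$ adapted to the filtration, with $x_1\wedge\dots\wedge x_r=\omega$. Let $k_i$ be the largest $k\leq\infty$ with $x_i\in\cS^{(k)}$, ordered increasingly. We define
$$\Reg^\bullet(\omega):=\prod_{k<\infty}\det(\langle x_i,x_j\rangle_k)_{k_i=k_j=k}.$$
By Proposition \ref{prop div} all the $k_i$ are finite, except that $k_r=\infty$ for $\bullet=\ac$ in the indefinite case. In that case we multiply the product by $x_r\otimes x_r$. If moreover $y=(\gamma-1)^jy'$ with $y_0'\neq0$ and $\gamma$ a generator of $\Gamma^\ac$, then the leading term of $y\otimes y^\iota$ is $(-1)^j(\gamma-1)^{2j}y_0'\otimes y_0'$.

\begin{theorem}\label{lead}
There is $A\in\QQ_p^\times$ such that
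$$\cL^{\cyc,\ast}=A\cdot\Reg^\cyc(\omega)\quad\text{and}\quad\cL^{\ac,\ast}=A\cdot\Reg^\ac(\omega).$$
\end{theorem}

\begin{proof}
By Lemma \ref{lem smith}, the leading term of $\Delta^\bullet(\Phi)$ is $\tau\Reg^\bullet(\omega)$, with $\tau$ independent of $\bullet$. The cyclotomic main conjecture for $E$ and $E^K$ \cite{BCS} shows that $U^\cyc$ is a unit of $\Lambda^\cyc[1/p]$. By Theorem \ref{main} we may take $A:=\tau U_0^\cyc=\tau U_0^\ac$.
\end{proof}

\subsection{The two conjectures}

Suppose that $\Sha(E/K)[p^\infty]$ is finite, and let $\omega$ be the wedge of a basis of $E(K)$ modulo torsion. Let $\omega_E$ be a N\'eron differential and put $\Omega_{E/K}:=|D|^{-1/2}\int_{E(\mathbb C)}|\omega_E\wedge\overline\omega_E|$. Then
\begin{equation}\label{period}
c_\phi^2/\Omega_{E/K}=\deg\phi\cdot\sqrt{|D|}/\|f\|^2.
\end{equation}
With $t_{E/K}:=\mathrm{Tam}(E/K)/\#E(K)_{\rm tors}^2$, define $\sS^\bullet(E/K)\in\QQ_p^\times$ and $\sS^\infty(E/K)\in\mathbb R^\times$ by
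\begin{align*}
\cL^{\bullet,\ast}&=e_p^2c_\phi^2\cdot t_{E/K}\cdot\sS^\bullet(E/K)\cdot\Reg^\bullet(\omega),\\
L^\ast(E/K,1)&=\Omega_{E/K}\cdot t_{E/K}\cdot\sS^\infty(E/K)\cdot\Reg^\infty(\omega).
\end{align*}
The leading term formulas of Bertolini-Darmon, of Mazur-Tate-Teitelbaum and of Birch and Swinnerton-Dyer assert that $\sS^\ac$, $\sS^\cyc$ and $\sS^\infty$ respectively are equal to $\#\Sha(E/K)$. Normalizations of the first formula vary in the literature. By (\ref{GZ}) and (\ref{period}), ours is the one for which
\begin{equation}\label{low}
\sS^\ac(E/K)=\sS^\infty(E/K)\quad\text{if }\ord_{s=1}L(E/K,s)\leq1.
\end{equation}
We define $\sS^\cyc$ and $\sS^\infty$ for curves over $\QQ$ in the same way, using the real period and the multiplier $(1-\alpha^{-1})^2$.

\begin{corollary}\label{equiv}
We have $\sS^\ac(E/K)=\sS^\cyc(E/K)$. If $\Sha(E/K)$ is finite, then any two of the following imply the third: the Bertolini-Darmon formula for $E/K$, the Mazur-Tate-Teitelbaum formula for $E$, and that for $E^K$.
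\end{corollary}

\begin{proof}
The first claim is Theorem \ref{lead}. The cyclotomic Selmer complex of $E/K$ is the orthogonal sum of those of $E$ and $E^K$. Passing from $\QQ$ to $K$ doubles the N\'eron-Tate height and every derived cyclotomic height. Together with (\ref{cycnorm}) and (\ref{period}), this gives
\begin{equation}\label{artin}
\sS^?(E/K)=\nu\cdot\sS^?(E/\QQ)\cdot\sS^?(E^K/\QQ)\qquad(?\in\{\cyc,\infty\}),
\end{equation}
with the same $\nu\in\QQ^\times$ in both cases. The true orders of the Tate-Shafarevich groups satisfy the same relation. This is the invariance of the Birch and Swinnerton-Dyer quotient under isogeny and restriction of scalars \cite{Mil}.
\end{proof}

\subsection{Rank two}

\begin{theorem}\label{ranktwo}
If $L(E,s)$ and $L(E^K,s)$ have simple zeros at $s=1$, then $\sS^\ac(E/K)=\sS^\infty(E/K)$, and the congruence of Theorem \ref{thm3} holds.
\end{theorem}

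\begin{proof}
Let $E'$ be $E$ or $E^K$. By Gross-Zagier and Kolyvagin it has rank one and finite Tate-Shafarevich group. By \cite{FH} there is an imaginary quadratic field $K'$ of discriminant less than $-4$, split at the primes dividing $NDp$, with $L(E'^{K'},1)\neq0$. The pair $(E',K')$ satisfies Hypothesis \ref{hyp} and is indefinite. Corollary \ref{equiv} and (\ref{low}) give $\sS^\cyc(E'/K')=\sS^\infty(E'/K')$. The interpolation formula gives the same equality for $E'^{K'}/\QQ$. By (\ref{artin}) it holds for $E'/\QQ$, even if the cyclotomic height on $E'(\QQ)$ vanishes.

Applying (\ref{artin}) to $(E,K)$, we get $\sS^\cyc(E/K)=\sS^\infty(E/K)$. Corollary \ref{equiv}, now in the definite case, gives the first claim.

The anticyclotomic height is symmetric and $\langle P^\pm,P^\pm\rangle_1=0$, so its determinant on $P^+,P^-$ is $-\langle P^+,P^-\rangle_1^2$. Also $\theta\in I$, so $\theta\theta^\iota\equiv-\theta^2\pmod{I^3}$. If $\langle P^+,P^-\rangle_1\neq0$, the congruence follows from the first claim and (\ref{period}). Otherwise $\cL^\ac\in I^3$ by Theorem \ref{lead}, and both sides vanish.
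\end{proof}

\appendix

\section{Presentations and regulators}\label{app}

\subsection{Presentations}

\begin{lemma}\label{lem pres}\
\begin{itemize}
\item[(i)] Let $\Phi$ and $\Phi'$ present the same complex over $\Lambda$. There is $w\in\Lambda^\times$ with $\mathfrak b_{\Phi'}=w\mathfrak b_\Phi$ and $\det\Phi'=w\det\Phi$. Over any $\Lambda$-algebra in which $\det\Phi$ vanishes, $\adj\Phi'=w\adj\Phi$ as maps $H^2\to H^1$.
\item[(ii)] Let $C$ and $C'$ be complexes admitting presentations, with an isomorphism $C/p^k\simeq C'/p^k$. Then they have presentations $\Phi\equiv\Phi'\pmod{p^k}$ in which this isomorphism is the identity.
\end{itemize}
\end{lemma}

\begin{proof}
After a change of bases, a presentation is the sum of an identity matrix and a minimal one, that is, one with entries in the maximal ideal. The identity summand does not affect the objects in (i). A derived isomorphism between minimal complexes over a local ring is an isomorphism of complexes. So in (i) we may assume $\Phi'=X\Phi Y^{-1}$, and we take $w=\det X/\det Y$. In (ii), choose minimal presentations and lift the two invertible matrices from $\Lambda/p^k$ to $\Lambda$.
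\end{proof}

\subsection{Regulators}

The following is a form of the descent formulas of \cite{BD95} and \cite{Sano}. We include a proof because we need the exact constant. The notation is that of \S \ref{sec lead}.

\begin{lemma}\label{lem smith}
The leading term of $\Delta^\bullet(\Phi)$ is $\tau\Reg^\bullet(\omega)$, where $\tau\in\QQ_p^\times$ depends only on $\Phi_0$, on $\omega$ and on the pairing (\ref{dual}) over $\QQ_p$.
\end{lemma}

\begin{proof}
Put $t:=\gamma-1$, for a generator $\gamma$ of $\Gamma^\bullet$. Over the localization of $\Lambda^\bullet$ at $(t)$, choose bases $(\widetilde x_i)$ and $(\widetilde z_i)$ with $\Phi^\bullet\widetilde x_i=t^{k_i}\widetilde z_i$. Here $1\leq k_1\leq\dots\leq k_r\leq\infty$, $k_i=0$ for $i>r$, and $t^\infty=0$. Denote the reductions modulo $t$ by $x_i$ and $z_i$. Then $x_1,\dots,x_r$ is an adapted basis of $\cS$, and we may scale it so that its wedge is $\omega$. Put
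$$u:=\det(z_i)/\det(x_i),\qquad G:=(\langle z_i,x_j\rangle)_{i,j\leq r},\qquad\tau:=u/\det G.$$
For every matrix $\Psi$ over $\QQ_p$ we have
$$\det(\Phi_0+X\Psi)\equiv\tau\det(\langle\Psi x_i,x_j\rangle)_{i,j\leq r}\,X^r\pmod{X^{r+1}}.$$
So $\tau$ depends only on the stated data.

Self-duality of the complex gives $t^{k_i}\langle\widetilde z_i,\widetilde x_j\rangle=\pm(t^\iota)^{k_j}\langle\widetilde x_i,\widetilde z_j\rangle$. Hence $\langle z_i,x_j\rangle=0$ if $k_i<k_j$, and $G$ is block triangular. If $k_i=k_j=k<\infty$, then $\langle x_i,x_j\rangle_k=t^k\langle z_i,x_j\rangle$.

Let $\varrho$ be the sum of the finite $k_i$. If $k_r<\infty$, the leading term of $\det\Phi^\bullet$ is $ut^\varrho=\tau\Reg^\bullet(\omega)$. If $k_r=\infty$, the leading term of $\adj\Phi^\bullet$ sends $z_r$ to $ut^\varrho x_r$ and kills the other $z_i$. It is therefore the map
$$z\mapsto\frac{ut^\varrho}{\langle z_r,x_r\rangle}\langle z,x_r\rangle x_r,$$
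which is again $\tau\Reg^\bullet(\omega)$.
\end{proof}

\end{document}
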